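\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2.}}
\numberwithin{equation}{section}

\title[Classification of collapsing-ring blowup]{Classification of collapsing-ring blowup for the radial Keller-Segel system in three dimensions and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nonnegative radial solutions of the parabolic-elliptic Keller-Segel system in $\R^d$, $d\ge3$. Collot, Ghoul, Masmoudi and Nguyen constructed solutions whose mass concentrates on a thin ring collapsing to a point. We prove that, up to superposition, mass cannot concentrate at the blowup time in any other way. A Dirac mass is always carried by finitely many rings, with a universal profile and explicit laws. For $3\le d\le9$, a solution that forms no Dirac mass blows up with type I, so that all radial type II blowups with bounded blowup set are classified. Conversely, any number of rings with any masses occurs. We also show that every compactly supported bump which is not maximal at the origin produces a single stable ring once its amplitude is large.
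\end{abstract}

\maketitle

\section{Introduction}

\subsection{Singularity formation for radial solutions}

The parabolic-elliptic Keller-Segel system
\begin{equation}\label{KS}
\pa_t u=\nabla\cdot(\nabla u-u\nabla\Phi_u),\qquad -\Delta\Phi_u=u\qquad\text{in }\R^d
\end{equation}
describes cells, or gravitating particles, which diffuse and drift in the potential that they create. In this paper the datum $u_0\in L^\infty(\R^d)$ is always nonnegative and radial. It generates a unique maximal classical solution on an interval $[0,T)$, see \cite{GMS,CS}. When $T<\infty$, the blowup is of type I if $(T-t)\|u(t)\|_{L^\infty}$ is bounded, and of type II otherwise.

For $d=2$ the radial dynamics is classified, see \cite{Mi} and the review \cite{BC}. For $d\ge3$ several mechanisms coexist:
\begin{itemize}
\item[-] Type I blowup, either self-similar \cite{BCKSV,CZ} or on a flatter scale \cite{NNZ}.
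\item[-] Type II concentration of a stationary state, for $d\ge11$ \cite{Se,MS1,HQSW}.
\item[-] Type II collapse of a ring, that is, of a thin spherical layer.
\end{itemize}
The last one was found formally by Herrero-Medina-Vel\'azquez \cite{HMV}. Collot-Ghoul-Masmoudi-Nguyen \cite{CGMN} proved that it occurs for an open set of radial data close to an already formed ring. Their solutions behave like $\lambda^{-2}W((|x|-R)/\lambda)$, where
\[
W(\xi)=\tfrac18\cosh^{-2}(\xi/4),\qquad \lambda\sim R^{d-1}/M,\qquad R^d\sim\tfrac d2M(T-t).
\]
The nonradial solutions of \cite{HNS,BDPM} concentrate on circles and are of a different nature.

The classification results known for $d\ge3$ have hypotheses which exclude rings. Giga-Mizoguchi-Senba \cite{GMS} treat type I solutions. Mizoguchi-Senba \cite{MS2} prove the type I rate for $3\le d\le9$ when $u_0$ is radially nonincreasing and the blowup set is not $\R^d$. Under the same monotonicity, the profile is described in \cite{SW,BZ,CS}. Dirac masses that grow continuously from zero in solutions continued past blowup are studied in \cite{F}.

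We make no assumption on the rate or on the shape of the solution. We only exclude blowup at spatial infinity:
\begin{equation}\label{H}
u\text{ is bounded on }\{|x|\ge r_0\}\times(0,T)\text{ for some }r_0>0.
\end{equation}
This holds automatically when $u_0\in L^1(\R^d)$.

\begin{theorem}[Classification]\label{th:1}
Let $d\ge3$, and let $u$ be a nonnegative radial solution of \eqref{KS} which blows up at time $T<\infty$ and satisfies \eqref{H}. There exist an integer $N\ge0$ and numbers $M_1,\dots,M_N>0$ such that the following holds as $t\uparrow T$.

\emph{(i)} In the sense of distributions, $u(t)\to|\mathbb S^{d-1}|(M_1+\dots+M_N)\delta_0+u(T)$, with $u(T)\in L^1_{\rm loc}$.

\emph{(ii)} The solution decomposes as
\begin{equation}\label{dec}
u(x,t)=\sum_{j=1}^N\frac1{\lambda_j(t)^2}W\Big(\frac{|x|-R_j(t)}{\lambda_j(t)}\Big)+\tilde u(x,t),
\end{equation}
where
\begin{equation}\label{law}
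\lambda_j=\frac{R_j^{d-1}}{M_j},\qquad R_j^d=d\,c_j(T-t)(1+o(1)),\qquad c_j=M_1+\dots+M_{j-1}+\frac{M_j}2,
\end{equation}
and, uniformly for $|x|\ge\sqrt{T-t}$,
\begin{equation}\label{rem}
\tilde u=o\big((T-t)^{-2+\frac2d}\big)\ \text{ if }N\ge1,\qquad \tilde u=O\big((T-t)^{-1}\big)\ \text{ if }N=0.
\end{equation}

\emph{(iii)} Either $(T-t)u$ is bounded in the core $|x|\le\sqrt{T-t}$, in which case \eqref{rem} holds uniformly on $\R^d$, or the following occurs: $d\ge10$, and there are $t_n\to T$ and $\rho_n=o(\sqrt{T-t_n})$ such that $\rho_n^2u(\rho_nx,t_n)$ converges locally uniformly to a positive bounded stationary solution.
\end{theorem}

\begin{corollary}[Type II blowup in dimensions $3$ to $9$]\label{cor}
If $3\le d\le9$, the following are equivalent: the blowup is of type II; a Dirac mass forms at time $T$; $N\ge1$. In that case
\[
\lim_{t\uparrow T}(T-t)^{2-\frac2d}\|u(t)\|_{L^\infty}=\frac18\max_{1\le j\le N}M_j^2(d\,c_j)^{-2+\frac2d}.
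\]
\end{corollary}

The list in Theorem \ref{th:1}(ii) cannot be shortened.

\begin{theorem}[Existence of all configurations]\label{th:2}
Let $d\ge3$, $N\ge1$ and $M_1,\dots,M_N>0$. For every small enough $T>0$ there is a nonnegative radial $u_0\in C_c^\infty(\R^d)$ whose solution blows up at time $T$ and satisfies \eqref{dec}--\eqref{rem} with exactly these masses, uniformly on $\R^d$.
\end{theorem}

Let $Z$ be the number of radii at which the mean of $u(t)$ over the centered ball equals $1/(T-t)$. We will see that $Z$ is finite and constant for $t$ close to $T$, and that $2N\le Z$. Let $\mathcal X$ be the set of nonnegative radial functions in $L^1\cap L^\infty(\R^d)$, with the topology of that space.

\begin{theorem}[Stability and large data]\label{th:3}
Let $d\ge3$, and let $\mathcal O$ be the set of $u_0\in\mathcal X$ for which $T<\infty$, $N=1$ and $Z=2$. For these data \eqref{rem} holds uniformly on $\R^d$. Moreover:

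\emph{(i)} $\mathcal O$ is open in $\mathcal X$, and $T$ and $M_1$ are continuous on $\mathcal O$.

\emph{(ii)} Let $f\in\mathcal X$ be continuous and compactly supported. Assume that, as a function of $|x|$, it is first nondecreasing and then nonincreasing, and that $f(0)<\max f$. Then $Af\in\mathcal O$ for all large $A$.
\end{theorem}

\begin{remark}
The condition $f(0)<\max f$ is necessary. Without it $f$ is nonincreasing, so that $Z\le1$ and $N=0$.
\end{remark}

\noindent\textbf{Comments.}
\emph{(i) Relation with earlier work.} For $N=1$, \eqref{dec}--\eqref{law} are the asymptotics of \cite{CGMN}. What is new is that they are necessary, that configurations with $N\ge2$ exist, and that rings emerge from data far from the profile. Corollary \ref{cor} removes the monotonicity assumption from the theorem of \cite{MS2}, with the rings as the only exceptions. Our proofs do not use \cite{CGMN}. That paper gives rates of convergence and allows sign-changing or nonintegrable perturbations, which Theorem \ref{th:3} does not cover.

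\emph{(ii) What is left open.} Concentration of a stationary state does occur for $d\ge11$, and is predicted for $d=10$ in \cite{HQSW}. We do not classify its rates. We also do not address nonradial perturbations, under which the rings are expected to be unstable \cite{CGMN}.

\subsection{Ideas of the proof}

\paragraph{\bf Mass as a coordinate.} In the volume variable $z=|x|^d/d$, the partial mass $m$ solves a Burgers equation whose viscosity vanishes at $z=0$, and a ring is a viscous shock. We regard the pressure $p=|x|^{2d-2}u$ as a function $P(\mu,t)$ of the mass level $\mu=m$. A shock joining the levels $\alpha$ and $\beta$ then becomes the fixed parabola $\frac12(\mu-\alpha)(\beta-\mu)$, whatever its position and width.

\smallskip
\paragraph{\bf Shocks persist.} Near a point where $(T-t)u$ is large, outside the core, the solution is close to an entire solution of the Burgers equation. The pressure of such a solution lies below a parabola and tends to it. A barrier shows that $P$, once above a parabola, essentially stays above it until time $T$. Hence $P$ converges to a union of parabolic arches.

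\smallskip
\paragraph{\bf Shocks carry all the concentrated mass.} The inviscid equation also allows a continuum of mass levels to reach the origin together, as for the homogeneous solution. On such levels only a finite amount of diffusion would remain before time $T$. Arbitrarily many oscillations could then be planted and would survive, which contradicts the monotonicity of the zero number.

\smallskip
\paragraph{\bf Absence of concentration.} If no Dirac mass forms, every persistent shock leaves a bump in $u(T)$. The zero number allows only finitely many bumps. In the core we adapt the intersection arguments of \cite{MM,MS2,CS}.

\section{Formulation of the problem}

\subsection{Volume and mass variables}

As in \cite{JL} we use the volume variable. We set
\[
r=|x|,\quad z=\frac{r^d}d,\quad s=T-t,\quad a(z)=r^{2d-2},\quad m=\int_0^zu\,dz,\quad w=\frac mz,\quad p=au.
\]
Radial functions are written as functions of $z$ unless stated otherwise. Note that $a'=2(d-1)r^{d-2}$ is increasing and concave in $z$. With $\Delta_k$ the radial Laplacian of $\R^k$, \eqref{KS} becomes
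\begin{gather}
m_t=am_{zz}+mm_z,\qquad u=m_z,\label{m}\\
w_t=\Delta_{d+2}w+\tfrac rdww_r+w^2,\qquad u=w+\tfrac rdw_r.\label{w}
\end{gather}
In the variable $r$, \eqref{m} is a heat equation with drift $mr^{1-d}-(d-1)/r$. Suppose that $\rho\le r/2$, $\rho^2\le t$, and $m\le\Lambda r^{d-1}/\rho$ on $\mathcal Q=[r-\rho,r+\rho]\times[t-\rho^2,t]$. Interior estimates then give, at the point $(r,t)$,
\begin{equation}\label{grad}
r^{d-1}u\le C(d,\Lambda)\rho^{-1}\operatorname{osc}_{\mathcal Q}m.
\end{equation}
In particular finite mass implies \eqref{H}.

Assume \eqref{H}. Let $\phi$ be a cut-off equal to $1$ for $r\le r_0$. Then
\[
\frac d{dt}\int\phi u\,dz=\int\big((a\phi')'-m\phi'\big)u\,dz\le C\Big(1+\int\phi u\,dz\Big),
\]
so that $m\le C(1+z)$ up to time $T$. The solution therefore extends smoothly to $z>0$, $0<t\le T$, where $u>0$ by the strong maximum principle. We set
\[
M_*=\lim_{z\downarrow0}m(z,T),\qquad\text{so that}\qquad u(t)\to|\mathbb S^{d-1}|M_*\delta_0+u(T).
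\]
The origin is the only blowup point. By interior estimates for \eqref{w},
\begin{equation}\label{unb}
w\text{ is unbounded on }[0,\zeta]\times(0,T)\text{ for every }\zeta>0.
\end{equation}

For $t>0$ and $0<\mu<m(\infty,t)$, define $X(\mu,t)$ by $m(X,t)=\mu$, and let $P(\mu,t)=p(X(\mu,t),t)$. As $t\to T$, $X(\mu,t)$ tends to $0$ if $\mu\le M_*$ and to a positive limit otherwise. From \eqref{m} we get $X_\mu=1/u=a/P$ and $X_t=a'-\mu-P_\mu$, with $a$ and its derivatives evaluated at $X$. Differentiating $P=a(X)/X_\mu$ in time gives
\begin{equation}\label{P}
aP_t=P^2(1+P_{\mu\mu})-a'P(\mu+P_\mu)+2d(d-1)r^{2d-4}P.
\end{equation}
Let $r(\mu,t)$ be the radius corresponding to $X(\mu,t)$, and $G(\mu,t)=\int_0^\mu X\,d\mu'$. Then
\begin{align}
\pa_\mu\big(r^{2-d}\big)&=-(d-2)/P,\label{tight}\\
G_t&=-\frac{\mu^2}2-P+\int_0^\mu a'(X)\,d\mu'.\label{G}
\end{align}
For a bounded interval $I$ with endpoints $\alpha<\beta$ we write
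\[
h_I(\mu)=\tfrac12(\mu-\alpha)(\beta-\mu),\qquad\mu\in\R.
\]

\subsection{Linear problems and the zero number}

We use the following classical result \cite{A,CP}. The drift is removed by an exponential factor.

\begin{lemma}\label{zero}
Let $v$ be a radial classical solution of $v_t=\Delta_kv+b\,rv_r+cv$ on a ball or an annulus, for $t_1<t\le t_2$. Assume that $b,c$ are radial, smooth and bounded, that $v$ is continuous up to $t_1$, and that $v$ does not vanish on the lateral boundary. For $t>t_1$, the number of zeros of $v$ in $r$ is finite and nonincreasing, and it drops whenever there is a multiple zero. A zero at the center is multiple. The number of sign changes never exceeds its value at $t_1$.
\end{lemma}

The lemma applies to $w_t$, to $u_r/r$ (with $k=d+2$), and to the difference of two solutions of \eqref{w}. It also applies to solutions of
\begin{equation}\label{lin}
\varphi_t=\Delta_{d+2}\varphi+\tfrac rdw\varphi_r+w\varphi.
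\end{equation}
For $\psi=z\varphi$, this equation reads, in the variables $(z,t)$ and $(\mu,t)$ respectively,
\begin{equation}\label{lin2}
\psi_t=a\psi_{zz}+m\psi_z,\qquad\qquad\psi_t=au^2\psi_{\mu\mu}.
\end{equation}
For every $T'$, the function $\varphi=1-(T'-t)w$ solves \eqref{lin}, with $\psi=z-(T'-t)m$. Under \eqref{H}, $1-sw$ is positive on $z\ge1$ for $t$ close to $T$. Hence for such $t$ it has a constant finite number $Z$ of zeros, all simple.

Suppose that $u_0$ is continuous and integrable, and that $1-T'u_0$ changes sign at most $k$ times. By Rolle's theorem so does $z-T'm(z,0)$. Thus
\begin{equation}\label{rolle}
1-(T'-t)w(\cdot,t)\text{ changes sign at most $k$ times, for all }t<\min(T,T').
\end{equation}

\subsection{Entire solutions of the Burgers equation}

Widder \cite{W} proved that every positive solution of $\phi_\sigma=\phi_{\xi\xi}$ on $\R^2$ has the form $\int e^{k\xi/2+k^2\sigma/4}d\nu(k)$, with $\nu$ a positive measure. Gallay-Scheel \cite{GS} used this to represent entire solutions of the Burgers equation. We need the following consequence.

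\begin{lemma}\label{liou}
Let $v$ be a nonconstant solution of $v_\sigma=v_{\xi\xi}+vv_\xi$ on $\R^2$, with $v_\xi$ bounded. Then the range of $v(\cdot,\sigma)$ is a bounded open interval $I$ independent of $\sigma$, and $0<v_\xi\le h_I(v)$. For every compact interval $J\subset I$ there is $\sigma_0>0$ such that $v_\xi(\cdot,\sigma_0)>h_J(v(\cdot,\sigma_0))$ wherever $v(\cdot,\sigma_0)\in J$.
\end{lemma}

\begin{proof}
By the Cole-Hopf transformation, $v=2\phi_\xi/\phi$ with $\phi$ as above. Let $\langle\cdot\rangle$ be the mean for the probability measure proportional to $e^{k\xi/2+k^2\sigma/4}d\nu$. Then $v=\langle k\rangle$ and $2v_\xi=\langle k^2\rangle-v^2>0$. The range of $v(\cdot,\sigma)$ is the interior $I$ of the convex hull of $\operatorname{supp}\nu$. For every bounded interval $J$,
\begin{equation}\label{var}
v_\xi=h_J(v)-\langle h_J(k)\rangle.
\end{equation}
Let $J=[\alpha,\beta]\subset I$. Choose $\delta>0$ such that $\nu$ charges both $(-\infty,\alpha-\delta]$ and $[\beta+\delta,\infty)$. For $\sigma>0$ the density of $\langle\cdot\rangle$ is proportional to $e^{\sigma(k+\xi/\sigma)^2/4}$. On one of the two half-lines, $|k+\xi/\sigma|$ exceeds its maximum over $J$ by at least $\delta$. Hence $\langle\mathbf 1_J\rangle\le Ce^{-\delta^2\sigma/4}$ uniformly in $\xi$. As $h_J\le0$ outside $J$,
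\[
v_\xi\ge h_J(v)-Ce^{-\delta^2\sigma/4}.
\]
It follows that $|J|^2/8\le\sup v_\xi$, so $I$ is bounded. The same inequality for a slightly larger $J$ gives the last assertion. Finally \eqref{var} with $J=I$ gives $v_\xi\le h_I(v)$.
\end{proof}

\subsection{The shock regime}

Consider solutions $u_n$ with blowup times $T_n<\infty$, possibly all the same, and points $(z_n,t_n)$. We denote by $r_n,s_n,a_n,m_n,U_n,p_n$ the values of $r,s,a,m,u,p$ for the $n$-th solution at the $n$-th point. We set $K_n=s_nU_n$, and drop the index from the solutions themselves.

\begin{definition}
The sequence $(z_n,t_n)$ is \emph{steep} if $K_n\to\infty$, $s_n\le Cr_n^2$ and $T_n\le Ct_n$. It is a \emph{shock sequence} if in addition $u\le CU_n$ on
\[
B_n=\big\{|\log(z/z_n)|\le K_n^{-1/4},\ |\log(s/s_n)|\le K_n^{-1/4}\big\}.
\]
\end{definition}

\begin{remark}\label{select}
A steep sequence can be turned into a shock sequence by changing $z_n$ and $s_n$ by factors $1+o(1)$. This is the doubling argument of \cite{PQS}. If $B_n$ contains a point where $su>16K_n$, move to that point and repeat. The total displacement of $\log z$ and $\log s$ is at most $2K_n^{-1/4}$. The process stops because $su$ is bounded on that compact region.
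\end{remark}

The main step of the paper is that a shock, however small its mass, survives until the blowup time.

\begin{proposition}[Persistence of shocks]\label{key}
Along a subsequence of any shock sequence, the functions
\[
v_n(\xi,\sigma)=\frac1{\sqrt{p_n}}\Big[m\Big(z_n+\frac{\sqrt{p_n}\,\xi-m_n\sigma}{U_n},\,t_n+\frac\sigma{U_n}\Big)-m_n\Big]
\]
converge in $C^\infty_{\rm loc}(\R^2)$ to a solution $v$ as in Lemma \ref{liou}. Its range $I$ satisfies $0\in I$ and $h_I(0)\ge1$. For every compact $J\subset I$ and every $\ep>0$, for $n$ large,
\begin{equation}\label{pers}
\liminf_{t\uparrow T_n}\ \min_{y\in J}\Big(\frac{P(m_n+\sqrt{p_n}\,y,t)}{p_n}-h_I(y)\Big)\ge-\ep.
\end{equation}
\end{proposition}

The proof is given in Section \ref{s:pers}.

\section{Control of the solution up to the blowup time}

\subsection{A priori bounds}

\begin{lemma}\label{apriori}
Every nonnegative radial solution satisfies, with $C=C(d)$,
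\begin{align}
m(z,t)&\le2z/s+2a'(z)&&\text{for }0\le t<T,\label{b1}\\
u(z,t)&\le C(r^{-2}+r^2s^{-2})&&\text{for }T/2\le t<T,\label{b2}\\
m(2z,t')&\ge\big(1-C(t'-t)r^{-2}\big)m(z,t)&&\text{for }0\le t\le t'<T.\label{b3}
\end{align}
The bound \eqref{b1} also holds when $T=\infty$.
\end{lemma}

\begin{proof}
The first bound is a local virial argument, in the spirit of \cite{BKZ}. By \eqref{G} and Jensen's inequality, $g=G/\mu$ satisfies $g_t\le-\mu/2+a'(g)$. If the right-hand side is negative at some time, $g$ decreases at least at that rate afterwards. Since $g>0$ until time $T$, we get $\mu/2\le a'(g)+g/s$ in all cases. As $g\le X$, this is \eqref{b1}.

Next, \eqref{b1} allows us to apply \eqref{grad} with $\rho=\min(r/2,s/r)$. This gives $u\le C\rho^{-2}$, which is \eqref{b2}.

Finally $m_t\ge am_{zz}$. For $z_1\le z\le3z_1$ and $t\ge t_1$ we compare $m$ with the subsolution $m(z_1,t_1)[1-(z/z_1-2)^2-C(t-t_1)r_1^{-2}]$. At $z=2z_1$ we obtain \eqref{b3}.
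\end{proof}

\begin{lemma}\label{loc}
Assume \eqref{H}. Then $p$ is bounded near $(0,T)$. Moreover $p(z_n,t_n)\to0$ whenever $(z_n,t_n)\to(0,T)$ and $z_n/s_n$ tends to $0$ or to $\infty$.
\end{lemma}

\begin{proof}
For small $r$ we may take $\rho=r^{d-1}$ in \eqref{grad}. This gives $p\le C\operatorname{osc}_{\mathcal Q}m\le C$. The case $z_n/s_n\to0$ follows from \eqref{b2}.

Let $\bar M=\sup_{z\le1}m$ and $L=\bar M+2$. For $z\le1$ we have $m_t\le am_{zz}+\bar Mm_z$. Given $t_0$ close to $T$, set $s_0=T-t_0$ and $y=(z-\bar Ms)/s_0$. On $0\le y\le2$, $t\ge t_0$, the comparison principle gives
\[
m\le m(Ls_0,t_0)+\bar M\big[(y-1)^2+C(t-t_0)s_0^{-2/d}\big].
\]
Taking $y=1$ and $t\to T$, we find $m(Ls_0,t_0)\ge M_*-Cs_0^{1-2/d}$. If $z_n/s_n\to\infty$, then $z\ge Ls$ throughout the cylinder $\mathcal Q$, because $\rho^2=o(z_n)$. So $m\ge M_*-o(1)$ on $\mathcal Q$. By monotonicity in $z$, also $m\le M_*+o(1)$ there. Hence $\operatorname{osc}_{\mathcal Q}m\to0$.
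\end{proof}

\subsection{Lower bound on the pressure and proof of Proposition \ref{key}}\label{s:pers}

\begin{lemma}\label{barrier}
Let $J=[\mu_-,\mu_+]$ with $\mu_->0$, and let $0<\gamma<1$. If $P(\cdot,t_0)\ge\gamma h_J$ on $J$, then on $J\times[t_0,T)$
\[
P\ge\gamma h_J-\frac{C(d)\mu_+^2}{1-\gamma}\Big(\mu_-^{-\frac2d}s_0^{1-\frac2d}+\mu_-^{-\frac2{d-2}}s_0\Big),\qquad s_0=T-t_0.
\]
\end{lemma}

\begin{proof}
For $\ep>0$ define $\theta$ by $\theta(t_0)=\ep$ and
\[
\theta'=\ep+\frac{(d-1)^2\mu_+^2}{(1-\gamma)\,r(\mu_-,t)^2}.
\]
Suppose that $P-\gamma h_J+\theta$ vanishes for a first time. Since $P>0$, this happens in the interior of $J$. At that point $P_t\le-\theta'$, $P_{\mu\mu}\ge-\gamma$, and
\[
\mu+P_\mu=(1-\gamma)\mu+\gamma\frac{\mu_-+\mu_+}2\le\mu_+.
\]
Then \eqref{P} gives
\[
P_t\ge\frac{(1-\gamma)P^2-a'\mu_+P}a\ge-\frac{a'^2\mu_+^2}{4(1-\gamma)a}=-\frac{(d-1)^2\mu_+^2}{(1-\gamma)r^2}>-\theta',
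\]
a contradiction. By \eqref{b1}, $r(\mu_-,t)^{-2}\le C[(\mu_-s)^{-2/d}+\mu_-^{-2/(d-2)}]$. We integrate in time, using $d\ge3$, and let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By \eqref{b1} and $s_n\le Cr_n^2$ we have $m_n\le Cz_n/s_n$. Therefore
\[
\frac{m_n}{U_nz_n}\le\frac C{K_n},\qquad\frac{\sqrt{p_n}}{U_nz_n}=\frac d{r_n\sqrt{U_n}}\le\frac C{\sqrt{K_n}},\qquad\frac1{U_ns_n}=\frac1{K_n}.
\]
So each compact set of $(\xi,\sigma)$ is mapped into $B_n$ for large $n$, and $a/a_n\to1$ there with all derivatives. We have
\[
\pa_\sigma v_n=\frac a{a_n}\pa_\xi^2v_n+v_n\pa_\xi v_n,\qquad0\le\pa_\xi v_n=\frac u{U_n}\le C,\qquad v_n(0,0)=0,\quad\pa_\xi v_n(0,0)=1.
\]
For a test function $\phi(\xi)$ of integral one, the equation gives $|\pa_\sigma\int\phi v_n|\le C(1+|\int\phi v_n|)$. Hence $v_n$ is locally bounded, and parabolic estimates give a limit $v$. Lemma \ref{liou} applies to it. Since $v(0,0)=0$, we get $0\in I$ and $1=v_\xi(0,0)\le h_I(0)$.

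Choose a compact interval $J'$ with $J\subset J'\subset I$, and $\gamma<1$, such that $\gamma h_{J'}\ge h_I-\ep/2$ on $J$. Let $\sigma_0$ be given by Lemma \ref{liou} for $J'$, and set $[\mu_-,\mu_+]=m_n+\sqrt{p_n}J'$. Since $P/p_n=(a/a_n)\pa_\xi v_n$, for large $n$ we have
\[
P(\cdot,t_n+\sigma_0/U_n)\ge h_{[\mu_-,\mu_+]}\quad\text{on }[\mu_-,\mu_+].
\]
The function $v$ takes values below $J'$ and $m$ is positive, so $\mu_-\ge c\sqrt{p_n}$ with $c>0$ independent of $n$. Thus $\mu_+\le C\mu_-\le Cz_n/s_n$. The loss in Lemma \ref{barrier} is then at most
\[
C\Big(\frac{z_n}{s_n}\Big)^{2-\frac2d}s_n^{1-\frac2d}+C\Big(\frac{z_n}{s_n}\Big)^{2-\frac2{d-2}}s_n\le C\frac{a_n}{s_n}\Big(1+\Big(\frac{s_n}{r_n^2}\Big)^{\frac2{d-2}}\Big)\le\frac{Cp_n}{K_n}.
\]
This is $o(p_n)$, which proves \eqref{pers}.
\end{proof}

A shock which does not reach the origin is visible in the final profile.

\begin{corollary}\label{missed}
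Consider a steep sequence for solutions satisfying \eqref{H} and $M_*=0$. Along a subsequence there are $0<\zeta_n\le3z_n$ such that
\[
u(\zeta_n,T_n)\to\infty\ \text{ if $s_n$ is bounded},\qquad\text{and}\qquad\zeta_nu(\zeta_n,T_n)>m(\zeta_n,T_n).
\]
\end{corollary}

\begin{proof}
By Remark \ref{select} we may assume that it is a shock sequence and look for $\zeta_n\le2z_n$. Let $m_n'=m_n(1-Cs_n/r_n^2)$, with $C$ as in \eqref{b3}. Then
\[
m_n-m_n'\le Cr_n^{d-2}\le C\sqrt{a_n/s_n}=o(\sqrt{p_n}).
\]
By \eqref{pers}, $m_n'>0$ and $P(m_n',T_n)\ge p_n/2$ for large $n$. The point $\zeta_n=X(m_n',T_n)$ is positive because $M_*=0$, and $\zeta_n\le2z_n$ by \eqref{b3}. Both $1/a$ and $z/a$ are decreasing. So $u(\zeta_n,T_n)\ge cU_n=cK_n/s_n$, and $\zeta_nu(\zeta_n,T_n)\ge cK_nz_n/s_n>m_n$.
\end{proof}

\subsection{Decomposition of the concentrated mass}

In the rest of this section $u$ is a fixed solution as in Theorem \ref{th:1}.

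\begin{proposition}\label{struct}
Assume $M_*>0$. There are levels $0=\mu_0<\dots<\mu_N=M_*$, with $2N\le Z$, having the following properties. Let $H=h_{(\mu_{j-1},\mu_j)}$ on each $(\mu_{j-1},\mu_j)$, and $H=0$ elsewhere. Then
\begin{align}
p-H(m)&\to0&&\text{as }(z,t)\to(0,T),\label{conv}\\
X(\mu,t)/s&\to\tfrac12(\mu_{j-1}+\mu_j)&&\text{as }t\to T,\text{ for }\mu_{j-1}<\mu<\mu_j.\label{pos}
\end{align}
\end{proposition}

\begin{proof}
\step{1}{Convergence of the pressure} Let $(z_n,t_n)\to(0,T)$ with $m_n\to\bar m$ and $p_n\to\bar p>0$. By Lemma \ref{loc}, $z_n$ is comparable to $s_n$ and $u\le C/a$ near $(0,T)$. So this is a shock sequence. Let $v$ and $I$ be given by Proposition \ref{key}. We call $S=\bar m+\sqrt{\bar p}\,I$ a \emph{shock interval}. Its points are limits of values of $m$ near $(0,T)$, so $S\subset(0,M_*)$.

The solution does not depend on $n$. Using \eqref{pers} for one large $n$ and letting $\ep\to0$, we obtain
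\begin{equation}\label{low}
\liminf_{t\to T}P(\cdot,t)\ge h_S\quad\text{locally uniformly on }S.
\end{equation}
On the other hand, $v_\xi\le h_I(v)$ at $\sigma=0$ gives $\limsup_nP(\cdot,t_n)\le h_S$ on $S$, and $\bar p\le h_S(\bar m)$. Hence $\liminf_{t\to T}P(\cdot,t)=h_S$ on $S$, and $\bar p=h_S(\bar m)$. In particular, if two shock intervals meet, their parabolas agree on an open set and the intervals coincide.

Define $H=h_S$ on each shock interval $S$, and $H=0$ elsewhere. This is a Lipschitz function. Take any sequence $(z_n,t_n)\to(0,T)$ with $m_n\to\bar m$ and $p_n\to\bar p$. If $\bar p>0$, we have just seen that $\bar p=H(\bar m)$. If $\bar p=0$, then $\bar m$ lies in no shock interval by \eqref{low}, so $H(\bar m)=0$. This proves \eqref{conv}.

\step{2}{Positions and number of the shocks} For $\mu<M_*$ we integrate \eqref{G} from $t$ to $T$, and find $G/s\to\mu^2/2+H(\mu)$. Since $G$ is convex in $\mu$, at every point of $(0,M_*)$ where $H$ is differentiable we have
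\begin{equation}\label{Y}
\frac{X(\mu,t)-\mu s}s\to H'(\mu).
\end{equation}
On a shock interval this is \eqref{pos}. It also shows that $z-sm$ is eventually positive at a given level in the left half of each shock interval, and negative at a given level in its right half. It is positive at $z=1$. So the number $N$ of shock intervals satisfies $2N\le Z$.

\step{3}{There is no gap} It remains to show that the closures of the shock intervals cover $[0,M_*]$. If not, $H\equiv0$ on an open interval of $(0,M_*)$. There $X/s\to\mu$ by \eqref{Y}, locally uniformly by monotonicity. Let $J$ be a compact subinterval.

We claim that $su$ is bounded on the levels $\mu\in J$ for $t\ge T/2$. Otherwise Remark \ref{select} gives a shock sequence with $t_n\to T$ and $z_n/s_n\to\bar m\in J$. Then $m_n\to\bar m$, and \eqref{pers} gives $H(m_n)\ge p_n/2>0$ for large $n$. This is a contradiction. Consequently
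\[
au^2\le b(t):=Cs^{-2/d}\quad\text{on }J\times[T/2,T),\qquad\text{and}\qquad\int^Tb\,dt<\infty.
\]

Take $Z+2$ disjoint intervals $J_i=[\nu_i-\ell,\nu_i+\ell]\subset J$, in increasing order. Fix $t_1$ so close to $T$ that $\int_{t_1}^Tb\le\ell^2/8$, that $1-sw(\cdot,t_1)$ has exactly $Z$ zeros, all simple, and that $sw<1$ at $z=1$ for $t\ge t_1$. Let $\varphi$ solve \eqref{lin} on $\{z\le1\}\times[t_1,T)$ with $\varphi=0$ at $z=1$. We choose its initial value so that $\psi=z\varphi$ is smooth and compactly supported in $0<z<1$, with $|\psi|\le1$, and $\psi=(-1)^i$ on the levels $J_i$.

By \eqref{lin2} and the maximum principle, $|\psi|\le1$ for all $t\ge t_1$. Comparison in the mass variable then gives, on $J_i$,
\[
(-1)^i\psi\ge1-\frac{2(\mu-\nu_i)^2}{\ell^2}-\frac4{\ell^2}\int_{t_1}^tb.
\]
Hence $(-1)^i\psi(\nu_i,t)\ge1/2$ for all $t\in[t_1,T)$.

For small $\ep>0$, the solution $1-sw+\ep\varphi$ of \eqref{lin} has $Z$ zeros at time $t_1$. By Lemma \ref{zero} it has at most $Z$ zeros afterwards. Its product with $z$ is $z-sm+\ep\psi$, and $z-sm\to0$ at each level $\nu_i$. For $t$ close to $T$ it therefore has alternating signs at $Z+2$ points. This contradiction ends the proof.
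\end{proof}

\subsection{Type I bounds}

\begin{lemma}\label{outer}
If $M_*=0$, then $su$ is bounded on $\{r\ge\sqrt s\}$.
\end{lemma}

\begin{proof}
The profile $u(\cdot,T)$ is monotone near $0$. This is clear if it is constant. Otherwise choose a radius where $u_r(\cdot,T)\neq0$, and apply Lemma \ref{zero} to $u_r/r$ on the corresponding ball. It shows that $u_r(\cdot,T)$ changes sign finitely many times in that ball.

If the lemma fails, there is a steep sequence with $(z_n,t_n)\to(0,T)$. Corollary \ref{missed} gives $\zeta_n\to0$ with $u(\zeta_n,T)\to\infty$. So $u(\cdot,T)$ is nonincreasing near $0$, and $zu(z,T)\le m(z,T)$ there. This contradicts the second conclusion of that corollary.
\end{proof}

\begin{lemma}\label{core}
If $su$ is unbounded on $\{r\le\sqrt s\}$, then the second alternative of Theorem \ref{th:1}(iii) holds.
\end{lemma}

\begin{proof}
In this proof the space variable is $r$. By Lemma \ref{nonstat} there is $r_1>0$ with $w_t(r_1,T)\ne0$. Lemma \ref{zero}, applied to $w_t$ on $r\le r_1$, shows that $w_t(0,t)\neq0$ for $t$ close to $T$. So $u(0,t)=w(0,t)$ is eventually monotone.

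Let $\Theta(t)=\max_{r\le\sqrt s}u$. Arguing as in Remark \ref{select}, we find $t_n\to T$ with $K_n=s_n\Theta(t_n)\to\infty$ and $s\Theta\le16K_n$ for $|\log(s/s_n)|\le K_n^{-1/4}$. Let $\rho_n=\Theta(t_n)^{-1/2}$. The solutions $\rho_n^2u(\rho_nr,t_n+\rho_n^2\sigma)$ are uniformly bounded on cylinders which exhaust space-time. At $\sigma=0$ they take the value $1$ at a bounded radius, because \eqref{b2} gives $u\le Cr^{-2}$ for $r\le\sqrt s$. A subsequence converges to a bounded entire solution $\hat u\ge0$. The strong maximum principle gives $\hat u(0,0)>0$.

Since $\hat u(0,\sigma)$ is monotone, it has a positive limit as $\sigma\to+\infty$ or as $\sigma\to-\infty$. Translating in time in that direction, we obtain a bounded entire solution $U$ for which $U(0,\sigma)$ is a positive constant. Let $w_U$ be its mean over balls. Then $\pa_\sigma w_U$ vanishes at the center at all times. If it were nonzero at some point $(r_2,\sigma_2)$, its zero number on $[0,r_2]$ would drop at every time near $\sigma_2$, which is impossible. So $U$ is stationary. A diagonal argument gives the required convergence, along new sequences $t_n$ and $\rho_n$.

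Suppose now that $3\le d\le9$. The function $2d/r^2$ is a stationary solution of \eqref{w}, so Lemma \ref{nonstat} gives $r_3$ with $w(r_3,T)\neq2d/r_3^2$. On compact time intervals of $(0,T)$, $w-2d/r^2$ is negative near $r=0$. By Lemma \ref{zero} on annuli, its number of zeros in $(0,r_3]$ stays bounded as $t\to T$. But its rescalings converge to $w_U-2d/r^2$, which changes sign infinitely often by Lemma \ref{stat}. Hence $d\ge10$.
\end{proof}

\subsection{Conclusion of the classification}

\begin{proof}[Proof of Theorem \ref{th:1} and Corollary \ref{cor}]
Part (iii) is Lemma \ref{core}. If $M_*=0$ we take $N=0$, and (ii) is Lemma \ref{outer}. Let $M_*>0$, and set $M_j=\mu_j-\mu_{j-1}$ in Proposition \ref{struct}. Then (i) holds, and $c_j=(\mu_{j-1}+\mu_j)/2$. We define $R_j(t)=r(c_j,t)$ and $\lambda_j=R_j^{d-1}/M_j$. Then \eqref{law} follows from \eqref{pos}.

Let $\xi=(r-R_j)/\lambda_j$ and $q=(m-\mu_{j-1})/M_j$. Since $\lambda_j/R_j\to0$, \eqref{conv} gives, locally uniformly in $\xi$,
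\[
q_\xi=\Big(\frac{R_j}r\Big)^{d-1}\frac p{M_j^2}=\frac{H(\mu_{j-1}+M_jq)}{M_j^2}+o(1),\qquad q|_{\xi=0}=\frac12.
\]
The limiting equation has a Lipschitz right-hand side, equal to $q(1-q)/2$ on $[0,1]$. So $q\to Q=e^{\xi/2}/(1+e^{\xi/2})$ and $\lambda_j^2u\to Q'=W$, locally uniformly. This proves \eqref{rem} along sequences for which $(r-R_j)/\lambda_j$ stays bounded for some $j$.

Now take a sequence with $t\to T$, $r\ge\sqrt s$, and $|r-R_j|/\lambda_j\to\infty$ for all $j$. The sum in \eqref{dec} is then $o(s^{-2+2/d})$, and we must show the same for $u$. After extraction there are three cases.
\begin{itemize}
\item[-] If $z$ is bounded below, $u$ is bounded.
\item[-] If $z/s\to0$, then \eqref{b2} gives $u\le Cr^2s^{-2}=o(s^{-2+2/d})$.
\item[-] If $z\to0$ and $z\ge cs$, then $m$ has no limit point in a shock interval, because it is monotone in $z$ and $q\to Q$. So $p\to0$ by \eqref{conv}, and $u=p/a=o(s^{-2+2/d})$.
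\end{itemize}
This proves (ii). The corollary follows since $\max W=1/8$ and the distances between the rings are much larger than their widths.
\end{proof}

\begin{remark}\label{Z2N}
Suppose that $Z=2N\ge2$, and fix $0<\delta<M_1/2$. Step 2 of Proposition \ref{struct} then accounts for all the zeros of $1-sw$. Hence $sw<1$ on $[0,X(\delta,t)]$ for $t$ close to $T$. This excludes the second alternative in Theorem \ref{th:1}(iii), so \eqref{rem} holds on $\R^d$ in every dimension.
\end{remark}

\section{Existence and stability}

All data in this section belong to $\mathcal X$. We use the standard continuous dependence of the solution on $u_0\in\mathcal X$, on compact subintervals of $[0,T)$.

\subsection{Arrival of a shock at the origin}

The first lemma says that the region inside a shock cannot blow up before the shock arrives, provided it starts below the homogeneous blowup solution.

\begin{lemma}\label{shield}
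Let $0<10\delta\le\mu$ and $c>0$. There is $s_*=s_*(d,\delta,\mu,c)>0$ with the following property. Assume that $T-t_1\le s_*$, that $P\ge c$ on $[\delta,\mu]\times[t_1,T)$, and that $(T-t_1)w(\cdot,t_1)<1$ on $[0,X(\delta,t_1)]$. Then $M_*\ge\mu$.
\end{lemma}

\begin{proof}
For $s_*$ small, \eqref{b1} gives $X(\mu,t)\ge\mu s/4$. Then \eqref{tight} gives $X(\delta,t)\ge\mu s/5\ge2\delta s$. Suppose that $M_*<\mu$. Then $X(\mu,t)$ is bounded below, and by \eqref{tight} so is $X(\delta,t)$, say by $\zeta>0$. For $T'>T$ close enough to $T$, the solution $z-(T'-t)m$ of \eqref{lin2} is nonnegative on the parabolic boundary of $\{t\ge t_1,\ 0\le z\le X(\delta,t)\}$. It is therefore nonnegative inside. So $w\le1/(T'-T)$ for $z\le\zeta$, which contradicts \eqref{unb}.
\end{proof}

\begin{lemma}\label{semi}
Let $u_0^k\to u_0$ in $\mathcal X$, where $u$ blows up with $M_*>0$. Then $T_k\to T$ and $\limsup M_*^k\le M_*$. For every compact interval $J$ inside a shock interval of $u$ there is $c>0$ such that, for each $t_1$ close enough to $T$, we have $P^k\ge c$ on $J\times[t_1,T_k)$ for all large $k$.
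\end{lemma}

\begin{proof}
Continuous dependence gives $\liminf T_k\ge T$. If $T_k\ge T+\ep$ along a subsequence, \eqref{b1} gives $m\le2z/\ep+2a'(z)$ in the limit, and so $M_*=0$. Hence $T_k\to T$.

The $m^k$ are uniformly bounded. For fixed $z>0$ they are thus uniformly Lipschitz in $t\in[T/2,T_k)$, and $m^k(z,T_k)\to m(z,T)$. As $M_*^k\le m^k(z,T_k)$, the second claim follows.

Let $J'$ be a compact subinterval of the shock interval containing $J$ in its interior. By \eqref{conv}, $P(\cdot,t_1)>h_{J'}$ on $J'$ for $t_1$ close to $T$. The same holds for $P^k$ when $k$ is large. Lemma \ref{barrier} with $\gamma=1/2$ gives the last claim, with $c=\frac14\min_Jh_{J'}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:2}}

We use a shooting argument on the initial positions and masses of $N$ thin layers. Let $\mu_j=M_1+\dots+M_j$, and let $c_j$ be as in \eqref{law}. Fix $\eta>0$ such that the intervals $[c_j-4\eta,c_j+4\eta]$ are disjoint and contained in $(0,\infty)$. We choose $\delta>0$ small, and then the desired blowup time $T_0$ small. Constants in $O(\delta)$ depend only on $\eta$ and the $M_j$. The terms $o(1)$ tend to $0$ with $T_0$, uniformly in the parameters.

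\step{1}{The data} Let $\chi$ be smooth and even, positive exactly on $(-1,1)$, nonincreasing on $[0,1]$, and of integral one. For $(b,\nu)$ in the cube
\[
\mathcal C=\{|b_j|\le2\eta,\ |\nu_j-\mu_j|\le2\delta,\ 1\le j\le N\},
\]
and with $\nu_0=0$, we set
\[
u_0(z)=\sum_{j=1}^N\frac{\nu_j-\nu_{j-1}}{T_0^2}\,\chi\Big(\frac{z-(c_j+b_j)T_0}{T_0^2}\Big).
\]
By \eqref{b1} at $t=0$, the solution blows up at a time $T\le CT_0$, with $C$ independent of $\delta$. On the levels $[\nu_{j-1}+\delta/2,\nu_j-\delta/2]$, $P$ is continuous up to $t=0$ and $P(\cdot,0)\ge c(\delta)T_0^{-2/d}$. Lemma \ref{barrier} therefore gives $c_\delta>0$ such that, for $T_0$ small,
\begin{equation}\label{Ij}
P\ge c_\delta\quad\text{on }I_j\times[0,T),\qquad I_j=[\nu_{j-1}+\delta,\nu_j-\delta].
\end{equation}
On $[0,X(\delta,0)]$ we have $w(\cdot,0)\le C\delta/T_0<1/T$. By Lemma \ref{shield}, $M_*\ge c_1$. So $X(c_1,t)\to0$ as $t\to T$.

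\step{2}{Motion of the layers} For $t<\min(T,T_0)$, set $\sigma=T_0-t$ and $y_j(t)=X(c_j,t)/\sigma-c_j$. Thus $y_j(0)=b_j+o(1)$. Let $\psi$ be smooth and supported in $[-4\eta,4\eta]$, with $\psi(y)=y$ for $|y|\le7\eta/2$. Define
\[
F_j(t)=\frac1{M_j}\int\psi\Big(\frac z\sigma-c_j\Big)u\,dz.
\]
Using $u_t=(au_z+mu)_z$ and integrating by parts, we find
\[
\sigma F_j'=\frac1{M_j}\int_0^{\nu_N}\psi'\Big(\frac X\sigma-c_j\Big)\Big(\frac X\sigma-\mu\Big)d\mu+o(1).
\]
Suppose that $\max_i|y_i(t)|\le3\eta$. By \eqref{Ij} and \eqref{tight}, $X/\sigma=c_i+y_i+o(1)$ on $I_i$. The levels outside the $I_i$ have measure $2N\delta$. Moreover $I_j$ has length $M_j+O(\delta)$ and midpoint $c_j+O(\delta)$. So both $F_j$ and $\sigma F_j'$ equal $y_j+O(\delta)+o(1)$. With our choice of constants,
\begin{equation}\label{ode}
|F_j-y_j|\le\eta/4,\qquad|\sigma F_j'-F_j|\le\eta/4\qquad\text{whenever }\max_i|y_i|\le3\eta.
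\end{equation}

Let $t^*$ be the first time at which $\max_j|F_j|\ge\eta$. By \eqref{ode} and continuity, $\max_j|y_j|<3\eta$ up to that time. If there is no such time, we call the parameter \emph{trapped} and set $t^*=T_0$. In that case $T=T_0$. Indeed $T<T_0$ would give $y_1\to-c_1$ by Step 1, while $T>T_0$ would give $X(c_1,T_0)=0$ before blowup.

When $t^*<T_0$, every component with $|F_j(t^*)|\ge\eta$ satisfies $F_jF_j'>0$ at $t^*$, by \eqref{ode}. Hence $t^*$ is continuous on $\mathcal C$. So are the functions
\[
f_j=(T_0-t^*)F_j(t^*),
\]
defined as $0$ at trapped parameters. Their common zero set is the set $\mathcal K$ of trapped parameters, which is thus compact. On the faces $b_j=\pm2\eta$ we have $t^*=0$ and $\pm f_j>0$.

\step{3}{Trapped solutions} For a parameter in $\mathcal K$, $X\to0$ on each $I_j$. By \eqref{Ij}, each $I_j$ lies in a shock interval. These $N$ intervals are distinct, by \eqref{pos} and $|y_j|\le3\eta$. Since $1-Tu_0$ changes sign at most $2N$ times, \eqref{rolle} gives $Z\le2N$. So there are exactly $N$ rings, and Remark \ref{Z2N} applies. Their levels $\mu_j^\infty$ satisfy $|\mu_j^\infty-\nu_j|\le\delta$; for $j=N$ we use $M_*\le\nu_N$.

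The $\mu_j^\infty$ are continuous on $\mathcal K$. To see this, apply Lemma \ref{semi} to a convergent sequence in $\mathcal K$, with $J=[\mu_{j-1}^\infty+\ep,\mu_j^\infty-\ep]$. Since $c_j\in J$, \eqref{tight} shows that $X^k\to0$ on $J$ as $t\to T_0$. So $J$ lies in the $j$-th shock interval of $u^k$ for large $k$. This gives both semicontinuities for $j<N$, and the lower one for $j=N$. The upper one for $j=N$ is part of Lemma \ref{semi}.

\step{4}{Choice of the parameters} By Tietze's theorem, $\mu_j^\infty-\nu_j$ extends to a continuous function $e_j$ on $\mathcal C$ with $|e_j|\le\delta$. Let $g_j=\nu_j+e_j-\mu_j$. Then $\pm g_j>0$ on the faces $\nu_j=\mu_j\pm2\delta$. By the Poincar\'e-Miranda theorem, $(f,g)$ vanishes at some point of $\mathcal C$. That parameter is trapped, and $\mu_j^\infty=\mu_j$ for all $j$. \qed

\subsection{Proof of Theorem \ref{th:3}}

The uniformity of \eqref{rem} follows from Remark \ref{Z2N}.

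\step{1}{Openness} Let $u_0^k\to u_0\in\mathcal O$, and fix $0<\delta<M_1/20$. By Lemma \ref{semi}, $T_k\to T$. Take $t_1$ close to $T$. The two zeros of $1-(T-t_1)w(\cdot,t_1)$ are simple, and this function is positive on $[0,X(\delta,t_1)]$ by Remark \ref{Z2N}. Both properties pass to $1-(T_k-t_1)w^k(\cdot,t_1)$ for large $k$. The bound on the total mass excludes zeros in $z\ge1$ for $t\ge t_1$. So $Z_k\le2$ by Lemma \ref{zero}.

Lemma \ref{semi} with $J=[\delta,M_1-\delta]$, together with Lemma \ref{shield}, gives $M_*^k\ge M_1-\delta$. Hence $2\le2N_k\le Z_k\le2$, that is, $u_0^k\in\mathcal O$. Since $\delta$ is arbitrary and $\limsup M_*^k\le M_1$, we get $M_1^k\to M_1$. This proves (i).

\step{2}{Large data form a shock} Let $m_f(z)=\int_0^zf$ and $\bar f=\sup_zm_f(z)/z$. Since $f(0)<\max f$, we have $\bar f<\max f$. Fix $\tau$ with $1/\max f<\tau<1/\bar f$. Consider the data $Af$ along any sequence $A\to\infty$. Comparison with the homogeneous solution of \eqref{w}, \eqref{unb} and \eqref{b1} give
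\[
1/(A\bar f)\le T\le C/A.
\]
The function $\hat m(z,t)=m(z,t/A)/A$ solves $\hat m_t=A^{-1}a\hat m_{zz}+\hat m\hat m_z$ for $t\le\tau$, with datum $m_f$.

The characteristics $z-t\,m_f(z)$ of the inviscid equation stay positive for $t\le\tau$, because $\tau\bar f<1$. Two of them cross before time $\tau$, because $\tau\max f>1$. Let $D\subset(0,\infty)$ be a compact interval containing these two in its interior. If $\hat m_z$ were bounded on $D\times[0,\tau]$ along a subsequence, a limit of $\hat m$ would be a Lipschitz solution of the inviscid equation there, with datum $m_f$. This is incompatible with the crossing.

So there are points with $z\in D$ and $t\le\tau/A$ at which $u/A\to\infty$. At these points $s$ is comparable to $1/A$. Also $t\ge c/A$, since $u\le2A\max f$ for $t\le1/(2A\max f)$. They therefore form a steep sequence.

\step{3}{The shock reaches the origin} By \eqref{rolle}, $Z\le2$. It thus suffices to show that $M_*>0$ for all large $A$. If not, Step 2 and Corollary \ref{missed} give a solution for which $w_z(\cdot,T)>0$ at some point. Choose $0<\zeta'<\zeta''$ and $T'>T$ with
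\[
w(\zeta',T)<1/(T'-T)<w(\zeta'',T).
\]
For $t$ close to $T$, the function $1-(T'-t)w$ is positive at $\zeta'$, negative at $\zeta''$, and positive for large $z$. By \eqref{rolle} it changes sign at most twice, so it is nonnegative on $[0,\zeta']$. This contradicts \eqref{unb} and proves (ii). \qed

\appendix

\section{Stationary solutions}

We recall a classical phase plane argument.

\begin{lemma}\label{stat}
Let $m$ be a stationary solution of \eqref{m} on $z>0$, with $u=m_z>0$. Then $m\sim2r^{d-2}$ as $r\to\infty$. If $3\le d\le9$ and $u$ is bounded, then $m-2r^{d-2}$ changes sign infinitely often.
\end{lemma}

\begin{proof}
As functions of $\log r$, the quantities $\omega=m/r^{d-2}$ and $\kappa=r^2u$ satisfy
\[
\omega'=\kappa-(d-2)\omega,\qquad\kappa'=(2-\omega)\kappa.
\]
The function $\frac12(\omega-2)^2+\kappa-2(d-2)\log\kappa$ is proper on $\{\kappa>0\}$, and its derivative is $-(d-2)(\omega-2)^2$. By LaSalle's principle, $(\omega,\kappa)\to(2,2(d-2))$. The characteristic equation at this point is $\lambda^2+(d-2)\lambda+2(d-2)=0$. Its roots are nonreal for $3\le d\le9$, so nonconstant orbits spiral.
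\end{proof}

The next argument is that of \cite{MS2,CS}. It uses the backward uniqueness theorem of \cite{ESS}: a bounded classical solution of $|V_t-\Delta V|\le C(|V|+|\nabla V|)$ on $\{|x|>R\}\times[t_1,T]$ which vanishes at time $T$ vanishes identically.

\begin{lemma}\label{nonstat}
If $u$ blows up at time $T$ and satisfies \eqref{H}, then $w_t(\cdot,T)\not\equiv0$ on $r>0$.
\end{lemma}

\begin{proof}
Otherwise $m(\cdot,T)$ is stationary, and $m(\cdot,T)\sim2r^{d-2}$ by Lemma \ref{stat}. By \eqref{b3}, $w\le Cr^{-2}$ for large $r$, uniformly in time. The difference $V=w-w(\cdot,T)$ solves
\[
V_t=\Delta_{d+2}V+\tfrac rdwV_r+\big(u(\cdot,T)+w\big)V.
\]
The coefficients are bounded outside a ball, and $V(\cdot,T)=0$. So $V$ vanishes outside that ball for $T/2\le t\le T$. By spatial unique continuation it vanishes for all $r>0$. Then $u$ is stationary and does not blow up, a contradiction.
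\end{proof}

\end{document}
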